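# The singular set of a Ricci limit space has codimension one

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $(X,d,m)$ be a possibly collapsed Ricci limit space, or any $\mathrm{RCD}(K,N)$ space, of essential dimension $k$. We prove that $m(B_r(x))\le Cr^k$ at every point, locally uniformly. This strengthens Ren's theorem that all regular points have dimension $k$. We then prove that, outside a set of zero codimension-one measure, the tangent cone is unique and is either $\mathbb R^k$ or a $k$-dimensional half-space. The singular set has $\sigma$-finite codimension-one measure and is $(k-1)$-rectifiable with respect to that measure. This confirms, for renormalized limit measures, the codimension bound hoped for by Cheeger and Colding.

## 1. Introduction

Throughout, $(X,d,m)$ is an $\mathrm{RCD}(K,N)$ space with $N<\infty$, full support, and more than one point. This includes every nontrivial Ricci limit space with any renormalized limit measure. Let $\mathcal R_j$ be the set of points all of whose tangent cones are $\mathbb R^j$, and let $\mathcal S=X\setminus\bigcup_j\mathcal R_j$.

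Cheeger and Colding [CC1, p. 408] hoped that all regular points have the same dimension. They also hoped that $\mathcal S$ has codimension at least one, both in Hausdorff dimension and with respect to natural measures that charge the regular set.

### Previously known results

* There is a unique $k$, the *essential dimension*, with $m(X\setminus\mathcal R_k)=0$. For Ricci limits this is due to Cheeger–Colding [CC1] and Colding–Naber [CN]. For RCD spaces it is due to Mondino–Naber [MN] and Bruè–Semola [BS].
* Kapovitch–Li [KL] and Kitabeppu [Kit] showed that $\mathcal R_j=\emptyset$ for $j>k$. Ren [Ren] showed that $\mathcal R_j=\emptyset$ for $j<k$. That theorem is stated for Ricci limits, but its estimates are proved on RCD spaces. A single Euclidean tangent cone does not determine $k$ [LZ].
* The Hausdorff dimension of $\mathcal S$ can exceed $k$ (Pan–Wei [PW]). So the codimension statement fails for Hausdorff dimension, and the version relative to $m$ remains.
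* Perimeter measures are concentrated on $\mathcal R_k$ (Bruè–Pasqualetto–Semola [BPS2]).
* In the noncollapsed case $m=\mathcal H^N$, the singular set is stratified [CC1, DG]. Its top stratum is rectifiable, with unique half-space tangent cones (Bruè–Naber–Semola [BNS]).
* If $k=2$, then $X$ is a topological surface, possibly with boundary (Bruè–Deng [BD]).

For general collapsed spaces I am not aware of an earlier positive lower bound for the codimension of $\mathcal S$.

### New results

**Theorem A.** *For every compact $A\subset X$ there is $C<\infty$ such that*
$$m(B_r(x))\le Cr^k\qquad\text{for all }x\in A,\ 0<r\le1 .$$

No assumption is made on the tangent cones at $x$. Ren's theorem follows, in a stable form.

**Corollary 1.** *There is $\varepsilon(N)>0$ with the following property. Let $1\le j\le N$. Suppose that, for all small $r$, the ball $B_r(x)$ is within pointed Gromov–Hausdorff distance $\varepsilon(N)r$ of the $r$-ball in $\mathbb R^j$. Then $j=k$. In particular $\mathcal S=X\setminus\mathcal R_k$.*

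Following [CC2], the *codimension-one measure* associated with $m$ is $\mathfrak h=\sup_{\delta>0}\mathfrak h_\delta$, where
$$\mathfrak h_\delta(A)=\inf\Big\{\sum_i\frac{m(B_{r_i}(x_i))}{r_i}:\ A\subset\bigcup_iB_{r_i}(x_i),\ r_i\le\delta\Big\}.$$
Dividing by $r_i^\alpha$ instead of $r_i$ gives the codimension-$\alpha$ measure.

Let $\partial^*X$ be the set of points whose only tangent cone is $\mathbb R^{k-1}\times[0,\infty)$, based at the origin and carrying a multiple of Lebesgue measure.

**Theorem B.**

1. *$\mathfrak h\big(X\setminus(\mathcal R_k\cup\partial^*X)\big)=0$.*
2. *Up to an $\mathfrak h$-null set, $\mathcal S$ is a countable union of sets of finite $\mathfrak h$-measure, each bi-Lipschitz to a subset of $\mathbb R^{k-1}$. In particular, $\mathcal S$ has zero codimension-$\alpha$ measure for every $\alpha<1$.*
3. *Up to an $\mathfrak h$-null set, $\mathcal R_k$ is a countable union of sets bi-Lipschitz to subsets of $\mathbb R^k$.*

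Both exponents are sharp for Ricci limits. Flat Klein bottles collapse to an interval with Lebesgue measure. Hence $[0,1]\times T^{k-1}$ is a Ricci limit, and there $m(B_r(x))\asymp r^k$ and $\mathfrak h(\mathcal S)>0$. I do not prove that $\mathfrak h$ is locally finite on $\mathcal S$, which is known in the noncollapsed case [BNS].

### Method

Theorem A is deduced from the entropy estimates of the preprint [Ren]. They are stated in Section 3, and are the only input from that paper.

For Theorem B we assign a rank to each point, using harmonic functions. At a point of rank less than $k$ we find a distance function $d_p$ that is independent of these harmonic functions at every small scale. A superlinear estimate then forces the measure $\Delta d_p$ to have positive lower codimension-one density at almost every such point. This gives $\sigma$-finiteness, and a rigidity argument identifies the blow-ups.

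Harmonic replacement of distance functions and the segment inequality come from [CC0]. Propagating splitting maps outside a set of small codimension-one content is an idea of [BPS1].

## 2. Preliminaries

After rescaling and enlarging $N$, we assume $K=-1$ and $N>k$. Except in Section 3, $C$ and $c$ depend only on $N$, and $C_L$ depends only on $N$ and $L$. We write $d_p=d(p,\cdot)$ and $\operatorname{av}_Bf=m(B)^{-1}\int_Bf\,dm$. Rescaled spaces and functions are
$$X_{x,r}=\big(X,\ d/r,\ m/m(B_r(x)),\ x\big),\qquad f_{x,r}=\frac{f-f(x)}r .$$
The space $X_{x,r}$ is $\mathrm{RCD}(-r^2,N)$. If $r_i\to0$, a subsequence of $X_{x_i,r_i}$ converges in the pointed measured Gromov–Hausdorff sense to an $\mathrm{RCD}(0,N)$ space $(Y,o)$.

We use the following standard facts about $\mathrm{RCD}(-1,N)$ spaces, for radii at most $100$.

**(F1)** ([Ra], [Ch], [BB].) The space is proper and geodesic, and $m(B_R(x))\le C(R/r)^Nm(B_r(x))$ for $r\le R$. For Lipschitz $f$, $|\nabla f|$ equals the pointwise Lipschitz constant a.e. On $B=B_r(x)$,
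$$\operatorname{av}_B|f-\operatorname{av}_Bf|\le Cr\operatorname{av}_B|\nabla f|.$$
There is $\kappa(N)>1$ such that, if $6r<\operatorname{diam}X$ and $f\in W_0^{1,2}(B)$, then
$$(\operatorname{av}_B|f|^{2\kappa})^{1/\kappa}\le Cr^2\operatorname{av}_B|\nabla f|^2.$$

**(F2)** ([MN], [J], [G2].) There are cutoffs $0\le\phi\le1$, equal to $1$ on $B_r$ and supported in $B_{2r}$, with $r|\nabla\phi|+r^2|\Delta\phi|\le C$. Harmonic functions satisfy $\sup_{B_r}|\nabla h|\le Cr^{-1}\sup_{B_{2r}}|h|$ and
$$|\nabla\langle\nabla h,\nabla h'\rangle|\le|\operatorname{Hess}h||\nabla h'|+|\operatorname{Hess}h'||\nabla h|.$$
If the space is $\mathrm{RCD}(-\epsilon,N)$ and $h$ is harmonic near $\operatorname{supp}\phi$, Bochner's inequality gives
$$\int\phi|\operatorname{Hess}h|^2\le\frac12\int\Delta\phi\,(|\nabla h|^2-1)+\epsilon\int\phi|\nabla h|^2.\tag{2.1}$$

**(F3)** ([G1].) On $X\setminus\{p\}$, $\Delta d_p$ is a Radon measure, and $\Delta d_p\le C(1+1/d_p)\,m$.

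**(F4)** ([AH1], [AH2].) Let equi-Lipschitz functions $f_i$ converge locally uniformly to $f$ along a convergent sequence of spaces. If the $f_i$ are harmonic, then $f$ is harmonic and the convergence is locally strong in $W^{1,2}$. If the $\Delta f_i$ are measures with locally bounded masses, then $\Delta f_i\rightharpoonup\Delta f$.

The last assertion is the continuity of the weak–strong pairing of gradients. Indeed, each $\phi\in\mathrm{Lip}_c(Y)$ is a uniform and strong $W^{1,2}$ limit of equi-Lipschitz functions with uniformly bounded supports: extend $\phi$, run the heat flow for a short time, and cut off.

**(F5)** ([G3], [ABS].) An $\mathrm{RCD}(0,N)$ space containing a line splits off $\mathbb R$. If it carries $j$ harmonic functions with a.e. orthonormal gradients, it is a metric measure product $\mathbb R^j\times Z$ with these functions as coordinates. Here $Z$ is a point or an $\mathrm{RCD}(0,N)$ space.

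**(F6)** ([Kit], [KiL].) The essential dimension is lower semicontinuous under convergence. A space of essential dimension one is a line, a half-line, an interval or a circle, and its measure has a locally bounded density with respect to length.

On $X\setminus\{p\}$ we set
$$\mu_p=|\Delta d_p|,\qquad \eta_p(x,r)=\frac{r\,\mu_p(B_r(x))}{m(B_r(x))}.$$

**Lemma 2.**

*(a) If $r\le\min\{1,d(x,p)/4\}$, then $\eta_p(x,r)\le C$. If $r\le\min\{1,d(x,p)/10\}$ and $A\subset B_r(x)$, then $\mu_p(A)\le C\,\mathfrak h_r(A)$.*

*(b) Suppose that $r_i\to0$, $d(q_i,x_i)/r_i\to\infty$, $X_{x_i,r_i}\to Y$, and $(d_{q_i})_{x_i,r_i}\to b$. Then*
$$\frac{r_i\,\mu_{q_i}}{m(B_{r_i}(x_i))}\rightharpoonup-\Delta b .$$
*The function $b$ is $1$-Lipschitz. For all $y\in Y$ and $t>0$ there is $y'$ with $b(y)-b(y')=d(y,y')=t$. In particular $|\nabla b|=1$ a.e.*

*Proof.* (a) Integrate $\mu_p=2(\Delta d_p)^+-\Delta d_p$ against a Lipschitz cutoff and use (F3). For the second statement, sum the first over a cover of $A$.

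(b) The displayed measures are the total variations of the Laplacians of the rescaled functions. They have locally bounded masses by (a). The positive parts of these Laplacians tend to zero by (F3). Now apply (F4). The point $y'$ is a limit of points on geodesics to $q_i$. ∎

**Lemma 3.**

*(a) Let $\mu$ be a Radon measure on an open set containing $A$. Suppose $\limsup_{r\to0}r\mu(B_r(x))/m(B_r(x))>\lambda>0$ for all $x\in A$. Then $\mathfrak h(A)\le C\mu(A)/\lambda$, where $\mu(A)$ is the outer measure.*

*(b) If $\mathfrak h_r(A\cap B_r(x))=o\big(m(B_r(x))/r\big)$ as $r\to0$ for every $x\in A$, then $\mathfrak h(A)=0$.*

*Proof.* (a) Given an open $V\supset A$, apply the $5r$-covering lemma to the small balls $B_r(x)\subset V$ with $x\in A$ and $m(B_r(x))/r<\mu(B_r(x))/\lambda$. This gives $\mathfrak h_\delta(A)\le C\mu(V)/\lambda$ for every $\delta$.

(b) Fix $\epsilon>0$. Let $A'\subset A$ be a bounded set on which $\mathfrak h_r(A\cap B_r(x))\le\epsilon\, m(B_r(x))/r$ for all $r\le r_0$. The set $A$ is a countable union of such sets.

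Let $2\delta\le r_0$, and cover $A'$ by balls of radii $s_l\le\delta$ that meet $A'$. Each lies in a ball of radius $2s_l$ centred in $A'$. Hence
$$\mathfrak h_{2\delta}(A')\le C\epsilon\,\mathfrak h_\delta(A')\le C'\epsilon\,\mathfrak h_{2\delta}(A')<\infty,$$
where the second inequality uses doubling. If $C'\epsilon<1$, then $\mathfrak h_{2\delta}(A')=0$ for all small $\delta$. ∎

## 3. The volume bound

For $k=1$, Theorem A follows from (F6). Assume $k\ge2$ and fix $z\in X$. In this section constants may depend on $X$ and $z$.

The density $\theta(x)=\lim_{r\to0}m(B_r(x))/(\omega_kr^k)$ exists and is positive and finite a.e. [BS]. Put $\Phi=-\log\theta$ and $\Psi=\chi\Phi$. Here $0\le\chi\le1$ is Lipschitz, equals $1$ on $B_2(z)$, and vanishes outside $B_3(z)$.

Let $P_t$ be the heat semigroup and $H_t^y$ its kernel. Put
$$I_y(t)=\int|\nabla\log H_t^y|^2H_t^y\,dm,\qquad \mathrm{Ent}_y(t)=\int H_t^y\log H_t^y\,dm,$$
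$$D_t^y=(\operatorname{tr}\operatorname{Hess}-\Delta)(-\log H_t^y).$$

**Ren's estimates.** One has $\Phi\in L^2_{\rm loc}(m)$ [Ren, Theorem 1.2]. Moreover, there are $t_0\in(0,1)$ and $C$ such that the following hold for all $y\in B_1(z)$ and $0<a<t<t_0$.

**(R1)** [Ren, (2.2)]:
$$0\le tI_y(t)\le C,\qquad |\mathrm{Ent}_y(t)+\log m(B_{\sqrt t}(y))|\le C,\qquad\int d_y^2H_t^y\,dm\le Ct.$$

**(R2)** [Ren, Proposition 2.2 and Lemma 3.1]:
$$\int_t^{2t}\!\!\int(D_s^y)^2H_s^y\,dm\,ds\le \frac Ct,\qquad \int_0^{t_0}\Big|\partial_sP_s\Psi(y)-\int D_s^yH_s^y\,dm\Big|\,ds\le C .$$

**(R3)** [Ren, Proposition 3.3 and Lemma 3.1]: the function
$$\mathcal F_y(t)=tI_y(t)-\mathrm{Ent}_y(t)-\tfrac k2\log t+2P_t\Psi(y)$$
satisfies $\mathcal F_y(t)\le\mathcal F_y(a)+C$.

We also use the Gaussian bound of [JLZ]. With (F1), it gives
$$H_t^x(y)\le Ct^{-N/2}e^{-d(x,y)^2/5t}\qquad(x\in B_1(z),\ t\le1).\tag{3.1}$$

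*Proof of Theorem A.* Put $V_t(y)=\log\big(m(B_{\sqrt t}(y))/t^{k/2}\big)$. Along a suitable sequence $a\to0$ we have $P_a\Psi\to\Psi$ and $V_a\to\log\omega_k-\Psi$ a.e. on $B_1(z)$. So (R1) and (R3) give, as in [Ren],
$$V_t(y)\le\Psi(y)-2P_t\Psi(y)+C\qquad\text{for a.e. }y\in B_1(z)\text{ and all }t<t_0.\tag{3.2}$$

First take $t=t_0/2$. Both $V_t$ and $P_t\Psi$ are then bounded on $B_1(z)$. Hence $\Phi$ is essentially bounded below on $B_1(z)$. Since $z$ is arbitrary, $\Phi$ is locally essentially bounded below on $X$. Therefore
$$\Psi\ge-C\quad\text{a.e. on }X.\tag{3.3}$$
Next, (R2) and Cauchy–Schwarz give
$$|P_{2t}\Psi(x)-P_t\Psi(x)|\le C\qquad(x\in B_1(z),\ 2t<t_0).\tag{3.4}$$

Let $x\in B_{1/2}(z)$. By (F1), $V_t(x)\le V_t(y)+C+Cd(x,y)/\sqrt t$ for $y\in B_1(z)$. Insert (3.2) and integrate against $H_t^x\,dm$ over $B_1(z)$. By (R1), the mass $M=\int_{B_1(z)}H_t^x\,dm$ is at least $1/2$ for small $t$, and
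$$M\,V_t(x)\le C+\int_{B_1(z)}(\Psi-2P_t\Psi)\,H_t^x\,dm .$$

Outside $B_1(z)$ we have $H_t^x\le C$ by (3.1). Also $\|\Psi-2P_t\Psi\|_{L^1}\le3\|\Psi\|_{L^1}$. So extending the integral to all of $X$ changes it by a bounded amount. Using (3.4) and then (3.3),
$$M\,V_t(x)\le C+P_t\Psi(x)-2P_{2t}\Psi(x)\le C-P_{2t}\Psi(x)\le C .$$
Thus $m(B_r(x))\le Cr^k$ on $B_{1/2}(z)$ for all small $r$, and hence for all $r\le1$. A finite covering finishes the proof. ∎

Iterating over dyadic radii, Theorem A implies
$$\limsup_{r\to0}\frac{m(B_{2r}(x))}{m(B_r(x))}\ge2^k\qquad\text{for every }x\in X.\tag{3.5}$$

*Proof of Corollary 1.* Suppose there are counterexamples $(X^i,x_i)$ with $\varepsilon_i\to0$. We may assume that $j\ne k$ do not depend on $i$. By (3.5), we can choose $r_i$, as small as we like, at which the ratio in (3.5) is at least $2^{k-1/2}$.

The hypothesis at radius $r_i\varepsilon_i^{-1/2}$ shows that $X^i_{x_i,r_i}\to\mathbb R^j$. By (F5), the limit measure is a multiple of Lebesgue measure. Hence $j\ge k-\frac12$. On the other hand, $j\le k$ by (F6). So $j=k$, a contradiction. ∎

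## 4. Harmonic functions along every geodesic

An integral Hessian bound controls a function along almost every geodesic. We need control along every geodesic, with a power rate.

**Lemma 4.** *In an $\mathrm{RCD}(-1,N)$ space, let $r=d(x,y)\le1$, and let $z$ be any midpoint of $x$ and $y$. Let $h$ be harmonic and $1$-Lipschitz on $B_{20r}(x)$, and put $\delta=r\operatorname{av}_{B_{20r}(x)}|\operatorname{Hess}h|$. Then*
$$|h(x)+h(y)-2h(z)|\le C\delta^{\beta}r,\qquad\beta=\frac1{4N+1}.$$

*Proof.* Rescale so that $r=1$ and $m(B_1(x))=1$. We may assume $\delta\le1$. Put $B=B_2(x)$, and for $a\in B$ define
$$R_a=\langle\nabla h,\nabla\tfrac12d_a^2\rangle-h+h(a).$$

For a.e. $w\in B$ there is a unique geodesic $\gamma_{aw}:[0,1]\to B_4(x)$ from $a$ to $w$. The map $w\mapsto\gamma_{aw}(t)$ pushes $m|_B$ forward to a measure at most $Ct^{-N}m$ [GRS].

We apply the second-order differentiation formula of Gigli–Tamanini [GT] to these geodesics on each interval $[t_1,1]$ with $t_1>0$, after multiplying $h$ by a cutoff. It says that $t\mapsto h(\gamma_{a\,\cdot}(t))\in L^2(B)$ is $C^2$, with second derivative $\operatorname{Hess}h(\dot\gamma,\dot\gamma)$. The first derivative at $t=1$ is $\langle\nabla h,\nabla\frac12d_a^2\rangle$. Taylor's formula at $t=1$, followed by $t_1\to0$, gives
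$$|R_a(w)|\le T(a,w):=16\int_0^1|\operatorname{Hess}h|(\gamma_{aw}(t))\,dt\qquad\text{for a.e. }w\in B.$$
For $t\ge\frac12$ integrate first in $w$. For $t\le\frac12$ reverse the geodesic and integrate first in $a$. This gives $\int_B\int_BT\le C\delta$.

Let $0<\epsilon\le1/10$. By (F1), there are $x'\in B_{\epsilon^2}(x)$ and $y'\in B_{\epsilon^2}(y)$ with
$$\int_B(|R_{x'}|+|R_{y'}|)\,dm\le C\delta\epsilon^{-2N}.$$
On $B$ define
$$g=\tfrac12(d_{x'}^2+d_{y'}^2),\qquad\Theta=g-g(z)+d_z^2,\qquad\psi=(\epsilon^2-\Theta)_+ .$$

The function $\frac12(d_x^2+d_y^2)$ attains its minimum at $z$, and it differs from $g$ by at most $8\epsilon^2$ on $B$. Hence $\Theta\ge d_z^2-16\epsilon^2$. So $\psi$ is supported in $B_{5\epsilon}(z)$ and $\psi\le17\epsilon^2$. Since $\psi(z)=\epsilon^2$ and $\psi$ is $C$-Lipschitz, $\int\psi\,dm\ge c\,\epsilon^{2+2N}$.

Testing $\Delta h=0$ with $\psi^2$ gives $\int\psi\,\langle\nabla h,\nabla\Theta\rangle\,dm=0$. On the support of $\psi$,
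$$\langle\nabla h,\nabla\Theta\rangle=2h(z)-h(x)-h(y)+R_{x'}+R_{y'}+O(\epsilon).$$
Therefore $|2h(z)-h(x)-h(y)|\le C\epsilon+C\delta\epsilon^{-4N}$. Take $\epsilon=\delta^\beta/10$, or let $\epsilon\to0$ if $\delta=0$. ∎

## 5. The rank of a point and the key estimate

For a harmonic map $u=(u_1,\dots,u_j)$ with $j\le k+1$, let $G_u=(\langle\nabla u_a,\nabla u_b\rangle)_{a,b}$. Suppose that $u$ is $L$-Lipschitz on $B_\rho(x)$, where $\rho\le1$, and that
$$s\operatorname{av}_{B_s(x)}|\operatorname{Hess}u|^2\le\Lambda\qquad(0<s\le\rho).\tag{5.1}$$
By (F1) and (F2), the mean oscillation of $G_u$ on $B_s(x)$ is at most $CL\sqrt{\Lambda s}$. Summing over dyadic radii shows that $\bar G_u(x)=\lim_{s\to0}\operatorname{av}_{B_s(x)}G_u$ exists, and that
$$\operatorname{av}_{B_s(x)}|G_u-\bar G_u(x)|\le CL\sqrt{\Lambda s}\qquad(0<s\le\rho).\tag{5.2}$$

Fix a countable dense set $Q\subset X$. For $q,z\in Q$ and rational $0<\rho<\min\{1,\operatorname{diam}X/6\}$, consider the harmonic function $h$ on $B_\rho(z)$ with $h-d_q\in W^{1,2}_0(B_\rho(z))$. Let $\mathcal U$ be the countable family of all these functions.

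For $u\in\mathcal U^j$ and $L\in\mathbb N$, let $A(u,L)$ be the Borel set of points $x$ such that:

* $u$ is defined and $L$-Lipschitz on $B_{1/L}(x)$;
* (5.1) holds with $\Lambda=L$ and $\rho=1/L$;
* $\bar G_u(x)\ge L^{-1}\mathrm{Id}$.

For $j=0$ we take $u$ to be the constant map to $\mathbb R^0$, and $A(u,L)=X$.

**Lemma 5.** *Let $x_i\in A(u,L)$ and $r_i\to0$. Along a subsequence,*
$$X_{x_i,r_i}\to Y=\mathbb R^j\times Z,\qquad u_{x_i,r_i}\to u_\infty=G^{1/2}\pi ,$$
*where $G=\lim\bar G_u(x_i)$ and $\pi$ is the projection to $\mathbb R^j$, with $\pi(o)=0$. Moreover $j\le k$, and $Z$ is a point if $j=k$.*

*Proof.* By (F4) and (5.2), $u_\infty$ is harmonic with constant Gram matrix $G$. Apply (F5) to $G^{-1/2}u_\infty$, and then apply (F6). ∎

Define the *rank* of $x$ to be the largest $j$ such that $x\in A(u,L)$ for some $u\in\mathcal U^j$ and some $L$. By Lemma 5, the rank is at most $k$, and points of rank $k$ lie in $\mathcal R_k$.

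A *piece of rank $j$* is a set
$$E=E(u,L)=\{x\in A(u,L):\operatorname{rank}x=j\},\qquad u\in\mathcal U^j.$$
There are countably many pieces. They are Borel and they cover $X$.

**Proposition 6 (key estimate).** *Let $E=E(u,L)$ be a piece of rank $j$. Let $x_i\in E$, $r_i\to0$ and $q_i\in Q$, with $d(q_i,x_i)/r_i\to\infty$. Assume that*
$$X_{x_i,r_i}\to(Y,o),\qquad u_{x_i,r_i}\to u_\infty,\qquad(d_{q_i})_{x_i,r_i}\to b.$$
*Assume also that $\eta_i:=\eta_{q_i}(x_i,20r_i)\to0$, and that the $j+1$ components of $(u_\infty,b)$ are linearly independent on $B_1(o)$. Then*
$$\mathfrak h_{r_i}\big(E\cap B_{r_i}(x_i)\big)=o(\eta_i+r_i^2)\,\frac{m(B_{r_i}(x_i))}{r_i}.$$

Having $o(\eta_i+r_i^2)$ rather than $O(\eta_i+r_i^2)$ will be essential in Proposition 8.

*Proof.* We work in $X_{x_i,r_i}$, with measure $m_i$. Balls are centred at $x_i$ unless another centre is shown. Write $u_i=u_{x_i,r_i}$ and $b_i=(d_{q_i})_{x_i,r_i}$. Put $e_i=|\Delta b_i|(B_{20})$, so that $e_i\le C\eta_i$.

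Choose a ball $B^i$ with $B_{19}\subset B^i\subset B_{20}$, with centre in $Q$ and with rational radius in the original metric. Let $h_i$ be harmonic on $B^i$ with $w=b_i-h_i\in W_0^{1,2}(B^i)$. Up to rescaling and an additive constant, $h_i\in\mathcal U$. By the maximum principle and (F2), $|\nabla h_i|\le C$ on $B_9$.

*Step 1: we show that*
$$\int_{B^i}(|w|+|\nabla w|)\,dm_i\le Ce_i.\tag{5.3}$$
This is the truncation argument of Boccardo–Gallouët [BG]. If $e_i=0$ then $w=0$, so assume $e_i>0$.

Let $w_\lambda=\max\{-\lambda,\min\{w,\lambda\}\}$. It is a $W^{1,2}$ limit of functions in $\mathrm{Lip}_c(B^i)$ bounded by $\lambda$. Hence
$$\int|\nabla w_\lambda|^2\,dm_i=\int\langle\nabla b_i,\nabla w_\lambda\rangle\,dm_i\le\lambda e_i .$$
The Sobolev inequality gives $m_i\{|w|\ge\lambda\}\le C(e_i/\lambda)^\kappa$. With $\lambda=e_it^{2/(1+\kappa)}$ we get
$$m_i\{|\nabla w|>te_i\}\le C\Big(\frac{e_i}\lambda\Big)^\kappa+\frac{\lambda}{t^2e_i}\le Ct^{-2\kappa/(1+\kappa)}.$$
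Both $\kappa$ and $2\kappa/(1+\kappa)$ exceed $1$, and $m_i(B^i)\le C$. Integrating the two distribution functions gives (5.3).

It follows that $h_i\to b$ uniformly on $B_2$. Since $|\nabla b_i|=1$, it also follows that $\int_{B_6}\big||\nabla h_i|^2-1\big|\,dm_i\le C\eta_i$. By (2.1),
$$\int_{B_3}|\operatorname{Hess}h_i|^2\,dm_i\le C(\eta_i+r_i^2).\tag{5.4}$$

*Step 2: nondegeneracy at scale one.* Put $v_i=(u_i,h_i)$. After rescaling, (5.1) reads
$$s\operatorname{av}_{B_s(y)}|\operatorname{Hess}u_i|^2\le Lr_i\qquad(y\in E,\ s\le3).$$
Together with (5.4), this shows that $\int_{B_2}|\operatorname{Hess}v_i|^2\,dm_i\to0$.

It suffices to prove the proposition along a subsequence of any given subsequence. By the Poincaré inequality, we may therefore assume that $\operatorname{av}_{B_2}|G_{v_i}-\Gamma|\to0$ for a constant matrix $\Gamma\ge0$.

If $\xi^T\Gamma\xi=0$, then $\int_{B_2}|\nabla(\xi\cdot v_i)|^2\,dm_i\to0$. So $\xi\cdot(u_\infty,b)$ is constant on $B_1(o)$, and it vanishes at $o$. Linear independence gives $\xi=0$. Thus $\Gamma$ is positive definite.

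*Step 3: propagation to all scales.* Fix $\Lambda\ge1$. Let $W_i$ be the set of $y\in B_1$ such that
$$s\operatorname{av}_{B_s(y)}|\operatorname{Hess}h_i|^2>\Lambda\qquad\text{for some }s\le1/5 .$$
By the $5r$-covering lemma and (5.4), the content $\mathfrak h_1(W_i)$, computed in the rescaled space, is at most $C\Lambda^{-1}(\eta_i+r_i^2)$.

Let $y\in E\cap B_1\setminus W_i$. For large $i$, the map $v_i$ satisfies (5.1) at $y$ with constant $2\Lambda$ and $\rho=1/5$. By (5.2), for $s\le1/5$,
$$|\bar G_{v_i}(y)-\Gamma|\le C_L\sqrt{\Lambda s}+Cs^{-N}\operatorname{av}_{B_2}|G_{v_i}-\Gamma| .$$
Choose $s$ small and then $i$ large, both independently of $y$. Then $\bar G_{v_i}(y)$ is positive definite. So $y$ has rank at least $j+1$, which contradicts $y\in E$.

Hence $E\cap B_1\subset W_i$ for all large $i$. Since $\Lambda$ is arbitrary, scaling back proves the proposition. ∎

## 6. Points of low rank are detected by distance functions

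In this section and the next, $E=E(u,L)$ is a piece of rank $j<k$.

Call $p\in Q\setminus\{x\}$ *transversal* at $x\in E$ if the following holds. Whenever $r_i\to0$ and $X_{x,r_i}$, $u_{x,r_i}$, $(d_p)_{x,r_i}$ converge to $Y$, $u_\infty$, $b$, the components of $(u_\infty,b)$ are linearly independent on $B_1(o)$.

**Lemma 7.** *Every $x\in E$ has a transversal point. In every tangent cone $\mathbb R^j\times Z$ at $x$, the factor $Z$ is not a point.*

*Proof.* Put $\tilde u=\bar G_u(x)^{-1/2}(u-u(x))$. By Lemma 5, its blow-ups at $x$ are the projections $\pi$.

Suppose that $|\tilde u|\ge d_x/4$ near $x$. This is impossible if $j=0$. If $j\ge1$, it forces $Z$ to be a point in every tangent cone. Then $x\in\mathcal R_j$, contrary to Corollary 1. So, by continuity, there are points $p\in Q$ with $\ell=d(x,p)>0$ arbitrarily small and $|\tilde u(p)|<\ell/4$.

Let $\gamma$ be a unit-speed geodesic from $x$ to $p$, and let $s_n=2^{-n}\ell$. If $20\ell\le1/L$, then (5.1) gives
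$$s_n\operatorname{av}_{B_{20s_n}(x)}|\operatorname{Hess}\tilde u|\le C_Ls_n^{1/2}.$$
Lemma 4, applied to each component, gives
$$\left|\frac{\tilde u(\gamma(s_{n+1}))}{s_{n+1}}-\frac{\tilde u(\gamma(s_n))}{s_n}\right|\le C_L\,s_n^{\beta/2}.$$
Choose $p$ so that these errors sum to at most $1/4$. Then $|\tilde u(\gamma(s_n))|\le s_n/2$ for all $n$.

Given a blow-up sequence $r_i\to0$, choose $n_i$ with $s_{n_i}\in[r_i/4,r_i/2]$. A subsequence of $\gamma(s_{n_i})$ converges to a point $y\in Y$ with
$$d(o,y)=s\in[\tfrac14,\tfrac12],\qquad b(y)=-s,\qquad|\pi(y)|\le s/2 .$$
In particular $Z$ is not a point.

A linear dependence would give $b=e\cdot\pi$ on $B_1(o)$ for some $e\in\mathbb R^j$. Since $b$ is $1$-Lipschitz, $|e|\le1$. Then $|b(y)|\le s/2$, a contradiction. ∎

**Proposition 8.** *For $\mathfrak h$-a.e. $x\in E$ there is $p\in Q\setminus\{x\}$ with $\liminf_{r\to0}\eta_p(x,r)>0$.*

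*Proof.* Fix $p\in Q$. By Lemma 7, it suffices to show that
$$\{x\in E:\ p\text{ is transversal at }x,\ \liminf_{r\to0}\eta_p(x,r)=0\}$$
is $\mathfrak h$-null. Split this set into $A_0$, where $\limsup_{r\to0}\eta_p(x,r)=0$, and its complement $A_1$.

Let $x\in A_0$. Proposition 6, with $x_i=x$ and $q_i=p$, applies along a subsequence of any sequence $r_i\to0$. Hence $\mathfrak h_r(E\cap B_r(x))=o(m(B_r(x))/r)$. Lemma 3(b) gives $\mathfrak h(A_0)=0$.

Let $x\in A_1$. By doubling, the sequence $a_n=\eta_p(x,100^{-n})$ has lower limit $0$ and positive upper limit. So for each small $\epsilon>0$ there are infinitely many $n$ with $a_{n-1}<\epsilon\le a_n$. We can therefore choose $\epsilon_i\to0$ and $r_i=5\cdot100^{-n_i}$ with
$$\eta_p(x,20r_i)<\epsilon_i\le\eta_p(x,r_i/5),\qquad r_i^2\le\epsilon_i .$$
Along a subsequence, Lemma 2(a) and Proposition 6 give
$$\mu_p\big(E\cap B_{r_i}(x)\big)=o(\epsilon_i)\,\frac{m(B_{r_i}(x))}{r_i}=o\big(\mu_p(B_{r_i/5}(x))\big).$$

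Now fix an open set $U\Subset X\setminus\{p\}$ and $\tau>0$. Each $x\in A_1\cap U$ is the centre of a ball $B_r(x)\subset U$ with
$$\mu_p(E\cap B_r(x))\le\tau\,\mu_p(B_{r/5}(x)).$$
The $5r$-covering lemma, applied to the balls $B_{r/5}(x)$, gives $\mu_p(A_1\cap U)\le\tau\mu_p(U)$. Thus $\mu_p(A_1)=0$. The upper density of $\mu_p$ is positive at each point of $A_1$, so Lemma 3(a) gives $\mathfrak h(A_1)=0$. ∎

For $p\in Q$ and $n\in\mathbb N$, define the Borel set
$$F=F(E,p,n)=\{x\in E:\ d(x,p)\ge10/n,\ \ \eta_p(x,r)\ge1/n\text{ for }0<r\le1/n\}.$$
By Proposition 8, these sets cover $\mathfrak h$-almost all of $E$. By Lemma 3(a),
$$\mathfrak h(F\cap B)\le Cn\,\mu_p(F\cap B)<\infty\qquad\text{for every ball }B.\tag{6.1}$$
Lemma 3(a), applied to the restriction of $\mu_p$ to $X\setminus F$, shows that
$$\lim_{r\to0}\frac{r\,\mu_p(B_r(x)\setminus F)}{m(B_r(x))}=0\tag{6.2}$$
for $\mathfrak h$-a.e. $x\in F$.

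## 7. The tangent cones are half-spaces

**Proposition 9.** *Let $x\in F$ satisfy (6.2). In every tangent cone $\mathbb R^j\times Z$ at $x$, the factor $Z$ is $[0,\infty)$, based at $0$, with a multiple of Lebesgue measure. Every limit of points of $F$ lies in $\mathbb R^j\times\{0\}$. Moreover $j=k-1$, so $x\in\partial^*X$.*

*Proof.* Let $X_{x,r_i}\to Y=\mathbb R^j\times Z$, with $o=(0,z_0)$ and $(d_p)_{x,r_i}\to b$. By Lemma 7, $Z$ is not a point. By Lemma 2(b),
$$\mu^i:=\frac{r_i\,\mu_p}{m(B_{r_i}(x))}\rightharpoonup\mu:=-\Delta b .$$

Let $S=\operatorname{supp}\mu$. The lower bound in the definition of $F$ shows that every limit of points of $F$ lies in $S$. In particular $o\in S$. Conversely, by (6.2), the restriction of $\mu^i$ to $X\setminus F$ tends to zero on bounded sets. So every point of $S$ is a limit of points of $F$.

*Step 1: if $(v,z)\in S$, then no tangent cone of $Z$ at $z$ contains a line.*

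Otherwise, by (F5), $Y$ has a tangent cone $Y'=\mathbb R^j\times\mathbb R\times W$ at $(v,z)$, based at some point $(0,0,w)$. Let $\tau$ be the coordinate on the middle factor. A diagonal argument gives $y_l\in F$ and $s_l\to0$ such that
$$X_{y_l,s_l}\to Y',\qquad u_{y_l,s_l}\to\bar G_u(x)^{1/2}\pi,\qquad\frac{s_l\,\mu_p(B_{s_l}(y_l)\setminus F)}{m(B_{s_l}(y_l))}\to0.\tag{7.1}$$

On $Y'$, the functions $d_{(0,R,w)}-R$ converge locally uniformly to $-\tau$ as $R\to\infty$. A second diagonal argument gives $q_l\in Q$ with $d(q_l,y_l)/s_l\to\infty$ and $(d_{q_l})_{y_l,s_l}\to-\tau$.

Since $\tau$ is harmonic, Lemma 2(b) gives $\eta_{q_l}(y_l,20s_l)\to0$. The components of $(\pi,\tau)$ are linearly independent, so Proposition 6 applies. With Lemma 2(a), it gives
$$\mu_p\big(F\cap B_{s_l}(y_l)\big)\le C\,\mathfrak h_{s_l}\big(E\cap B_{s_l}(y_l)\big)=o\big(m(B_{s_l}(y_l))/s_l\big).$$
Together with (7.1), this yields $\eta_p(y_l,s_l)\to0$, contradicting $y_l\in F$.

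In particular, if $(v,z)\in S$, then $z$ is not an interior point of a geodesic of $Z$.

*Step 2: $b$ is affine along every geodesic of $Y$.*

On the open set $Y\setminus S$, the function $b$ is harmonic and $|\nabla b|=1$. By (2.1), $\operatorname{Hess}b=0$ there.

Consider a geodesic whose $Z$-component is not constant. By Step 1, its interior avoids $S$. Lemma 4 with $\delta=0$ shows that $b$ is locally midpoint-affine along this interior. By continuity, $b$ is affine along the whole geodesic. Since $Z$ is not a point, every other geodesic is a uniform limit of geodesics of this kind.

*Step 3: reduction to $Z$.*

Each function $b(\cdot,z)$ is affine on $\mathbb R^j$. Its linear part does not depend on $z$, because $|b(v,z)-b(v,z')|\le d(z,z')$ for all $v$. So $b(v,z)=e\cdot v+g(z)$ with $|e|\le1$.

Since $b$ is $1$-Lipschitz, $g$ is $\lambda$-Lipschitz with $\lambda=(1-|e|^2)^{1/2}$. We have $\lambda>0$, since otherwise $\mu=0$. Put $f=g/\lambda$. Then $f$ is $1$-Lipschitz and affine along all geodesics of $Z$.

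For the points $y=(v,z)$ and $y'=(v',z')$ of Lemma 2(b),
$$t=b(y)-b(y')\le|e|\,|v-v'|+\lambda\,d(z,z')\le t.$$
Equality holds throughout, which forces $d(z,z')=\lambda t$. Hence
$$\text{for all }z\in Z\text{ and }t>0\text{ there is }z'\text{ with }f(z)-f(z')=d(z,z')=t.\tag{7.2}$$
In particular, $Z$ is unbounded and $|\nabla f|=1$ a.e.

Testing $\Delta b=-\mu$ with product functions gives $\mu=\lambda\,\mathcal L^j\otimes\nu$, where $\nu=-\Delta f\ge0$. Thus $S=\mathbb R^j\times\Sigma$, where $\Sigma=\operatorname{supp}\nu$ contains $z_0$.

*Step 4: $\Sigma=\{z_0\}$.*

Let
$$|\partial^+f|(z)=\limsup_{z'\to z}\frac{(f(z')-f(z))_+}{d(z,z')}.$$
If $z\notin\Sigma$, a blow-up of $f$ at $z$ is harmonic with unit gradient. By (F5), it is a Euclidean coordinate. Hence
$$|\partial^+f|=1\quad\text{on }Z\setminus\Sigma.\tag{7.3}$$

Let $z\in\Sigma$. The function $-f$ is Lipschitz and geodesically convex on a proper space. By [AGS, Theorem 2.3.3 and §2.4], it has a curve of maximal slope starting at $z$. This is a locally absolutely continuous curve $c:[0,\infty)\to Z$ with $c(0)=z$ and
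$$(f\circ c)'=|\dot c|^2=|\partial^+f|^2(c)\qquad\text{a.e.}\tag{7.4}$$
In particular, $c$ is $1$-Lipschitz.

We claim that $c$ stays in $\Sigma$. Otherwise there are $t_1<t_2$ with $c(t_1)\in\Sigma$ and $c((t_1,t_2])\cap\Sigma=\emptyset$. By (7.3) and (7.4),
$$f(c(t_2))-f(c(t_1))=t_2-t_1=d(c(t_1),c(t_2)).$$
Take $z'$ from (7.2) at the point $c(t_1)$. Then
$$d(z',c(t_2))\ge f(c(t_2))-f(z')=d(z',c(t_1))+d(c(t_1),c(t_2)).$$
So $c(t_1)$ is an interior point of a geodesic, contrary to Step 1.

We claim next that $c$ is constant. Otherwise, by Kirchheim's metric differentiability theorem [Kir], there is $t>0$ with $|\dot c|(t)>0$ and
$$d(c(t+a),c(t+a'))=|\dot c|(t)\,|a-a'|+o(|a|+|a'|).$$
Every tangent cone at $c(t)\in\Sigma$ then contains a line, again contrary to Step 1.

By (7.4), it follows that $|\partial^+f|(z)=0$. Since $f$ is affine along geodesics, $z$ is a global maximum point of $f$. Together with (7.3), this shows that $\Sigma$ is exactly the set of maximum points of $f$.

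A geodesic joining two distinct points of $\Sigma$ would therefore lie in $\Sigma$, which Step 1 forbids. Hence $\Sigma=\{z_0\}$.

*Step 5: conclusion.*

Test $\Delta f=-\nu$ with $(1-d_{z_0}/r)_+$. This gives
$$0<\nu(\{z_0\})\le\frac{m_Z(B_r(z_0))}{r}\qquad\text{for all }r>0 .$$
Theorem A, applied to $Z$, shows that $Z$ has essential dimension one.

The space $Z$ is unbounded, and $z_0$ is not an interior point of a geodesic. By (F6), $Z=[0,\infty)$ with $z_0=0$, and $m_Z$ is absolutely continuous. By (7.2), $f(t)=f(0)-t$. This function is harmonic on $(0,\infty)$, so the density of $m_Z$ is constant. Limits of points of $F$ lie in $S=\mathbb R^j\times\{0\}$.

The tangent cone was arbitrary, so $m(B_{2r}(x))/m(B_r(x))\to2^{j+1}$. By (3.5), $j+1\ge k$. Hence $j=k-1$. ∎

## 8. Proof of Theorem B

Points of rank $k$ lie in $\mathcal R_k$. By Section 6, $\mathfrak h$-almost every point of rank less than $k$ lies in one of the countably many sets
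$$F^*=\{x\in F:\ (6.2)\text{ holds at }x\}.$$
By Proposition 9, $F^*\subset\partial^*X\subset\mathcal S$. This proves part 1. It also shows that, up to $\mathfrak h$-null sets, $\mathcal S$ is the union of the sets $F^*$, and $\mathcal R_k$ is the union of the pieces of rank $k$. By (6.1), bounded subsets of $F^*$ have finite $\mathfrak h$-measure.

It remains to construct the bi-Lipschitz maps. Let $A$ be either a nonempty set $F^*$ or a piece of rank $k$. The corresponding map $u$ takes values in $\mathbb R^{k-1}$ or in $\mathbb R^k$, respectively.

Let $x\in A$, and let $y_i\in A\setminus\{x\}$ converge to $x$. Blow up at the scales $r_i=d(x,y_i)$. Along a subsequence, $y_i$ converges to a point $y$ with $d(o,y)=1$. By Proposition 9 or Lemma 5, respectively, $|\pi(y)|=1$. Hence
$$\liminf_{A\ni y\to x}\frac{|u(y)-u(x)|}{d(x,y)}\ge L^{-1/2}.$$

So $A$ is the union over $l\ge L$ of the sets
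$$A_l=\big\{x\in A:\ |u(y)-u(x)|\ge\tfrac12L^{-1/2}d(x,y)\text{ for all }y\in A\cap B_{1/l}(x)\big\}.$$
Divide each $A_l$ into countably many sets of diameter less than $1/l$. The map $u$ is bi-Lipschitz on each of them. This proves parts 2 and 3. ∎
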